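\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ind}{\operatorname{index}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Poincar\'e recurrence for Lagrangian surfaces]{Poincar\'e recurrence for rational Lagrangian surfaces other than tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lagrangian Poincar\'e recurrence, Lagrangian packing, neck stretching}
\subjclass[2020]{53D12, 53D35}

\begin{document}

\begin{abstract}
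The Lagrangian Poincar\'e recurrence conjecture of Ginzburg and Viterbo predicts that a closed Lagrangian meets infinitely many of its images under the iterates of a Hamiltonian diffeomorphism. We prove it for every rational Lagrangian surface other than a torus inside the four-dimensional symplectic vector space, the projective plane, and any closed symplectic four-manifold with $c_1\cdot[\omega]>0$. The Lagrangian may be arbitrarily small. The main step is a packing bound: a ball of volume $V$ contains fewer than $4V/\delta^2$ disjoint Lagrangians of negative Euler characteristic with periods in $\delta\Z$. The order of this bound is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout the paper $(X,\omega)$ is a connected symplectic four-manifold, which is either closed or an open ball in the standard $\R^4$. Since $X$ has finite volume, a nonempty open subset must meet some of its images under the iterates of a Hamiltonian diffeomorphism $\phi$. A closed Lagrangian $L\subset X$ occupies no volume. Nevertheless, V.~Ginzburg and C.~Viterbo conjectured, in all dimensions, that
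$$\phi^k(L)\cap L\neq\emptyset\quad\text{for infinitely many } k\ge 1;$$
see \cite{GG1,GG2}. Behind this conjecture lies the Lagrangian packing problem: is there a bound on the number of pairwise disjoint Hamiltonian images of $L$ inside $X$? Both questions are hardest when $L$ is small, since $L$ is then displaceable and many disjoint images do exist.

We answer both questions affirmatively for all rational Lagrangian surfaces other than tori, in a class of four-manifolds that includes balls and the projective plane. Roughly speaking, a Lagrangian of negative Euler characteristic with periods in $\delta\Z$ behaves in a packing as if it had volume at least $\delta^2/4$.

Few cases of the conjecture are known in dimensions greater than two. Some concern special maps: V.~Ginzburg and B.~G\"urel \cite{GG1} proved recurrence for pseudo-rotations of projective spaces, and D.~Joksimovi\'c and S.~Seyfaddini \cite{JS} treated pseudo-rotations of Anosov--Katok type. Others concern special Lagrangians. Building on work of C.~Y.~Mak and I.~Smith \cite{MS}, L.~Polterovich and E.~Shelukhin \cite{PS} obtained packing bounds and recurrence for certain products of a circle with an equator in a non-monotone $S^2\times S^2$. R.~Hind and E.~Kerman \cite{HK} studied packings by integral Lagrangian tori, and showed that every such torus meets the Clifford torus when both factors of $S^2\times S^2$ have area two. S.~Faisal \cite{Faisal} has extended this intersection result to monotone toric manifolds. In all of these packing results the Lagrangian is large in relation to the ambient manifold.

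In the negative direction, F.~Bro\'ci\'c and E.~Shelukhin \cite{BS} found counterexamples to the conjecture in dimensions at least six, and J.~Schmitz \cite{Schmitz} found counterexamples in certain closed four-manifolds. These examples are tori that are not rational, so some hypothesis on $L$ is needed. To our knowledge, no closed Lagrangian in $\R^{2n}$, $n\ge2$, was previously known to satisfy the conjecture for all compactly supported $\phi$, or to have finite packing number in every ball that contains it.

\subsection{Preliminaries}
Lagrangians are closed and embedded unless we say otherwise. They need not be orientable. Homology has integer coefficients by default, and Hamiltonians on a ball have compact support. We write $\Vol(X)=\frac12\int_X\omega^2$. The open ball of radius $\sqrt{a/\pi}$ is denoted by $B^4(a)$. It is the complement of a line in the projective plane $\CP^2(a)$ whose lines have area $a$, and both spaces have volume $a^2/2$.

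Let $\delta>0$. A Lagrangian $L\subset X$, possibly disconnected, is {\bf $\delta$-rational} if
$$\omega(H_2(X,L))\subset\delta\Z,$$
and it is {\bf rational} if this holds for some $\delta$. We use the same words for the image of a Lagrangian immersion with transverse double points. Monotone Lagrangians in a ball or in $\CP^2$ are rational, and every Lagrangian in these spaces becomes rational after a small perturbation; see Lemma \ref{lma:dense}.

The {\bf packing number} $P(L,X)\in\{1,2,\ldots,\infty\}$ of a compact subset $L\subset X$ is the supremum of all $N$ for which there are Hamiltonian diffeomorphisms $\phi_1,\ldots,\phi_N$ of $X$ with $\phi_1(L),\ldots,\phi_N(L)$ pairwise disjoint. The {\bf return times} of $L$ under $\phi$ are the integers $k\ge1$ for which $\phi^k(L)\cap L\ne\emptyset$.

\subsection{Results}

\begin{mainthm}\label{thm:main}
Let $L\subset(X,\omega)$ be a connected rational Lagrangian. Assume that one of the following holds:
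\begin{enumerate}
\item $X$ is a ball, or is closed with $c_1(X)\cdot[\omega]>0$, and $L$ is not a torus; {\bf or}
\item $X$ is closed with $b_2^+(X)=1$, and $\chi(L)\neq0$.
\end{enumerate}
Then $P=P(L,X)$ is finite. For every Hamiltonian diffeomorphism of $X$, the first return time of $L$ is at most $P$, and the set of return times has bounded gaps and lower density at least $1/P$.
\end{mainthm}

A compactly supported Hamiltonian isotopy of $\R^4$ is supported in a ball, so the theorem applies to $\R^4$ as well. Its main ingredient is the following bound, in which the Lagrangians need not be isotopic, or even diffeomorphic, to each other.

\begin{mainthm}\label{thm:packing}
Let $L_1,\ldots,L_N\subset(X,\omega)$ be pairwise disjoint connected Lagrangians of negative Euler characteristic whose union is $\delta$-rational.
\begin{enumerate}
\item If $X$ is a ball or a projective plane, then $N<4\Vol(X)/\delta^2$.
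\item If $X$ is closed with $b_2^+(X)=1$, then $N\le4\Vol(X)/\delta^2+C/\delta$, where $C$ depends only on $(X,\omega)$.
\end{enumerate}
\end{mainthm}

\begin{rmk}
\begin{enumerate}
\item A.~Givental \cite{Givental} constructed Lagrangian embeddings in $\R^4$ of the non-orientable surfaces with $\chi=-4,-8,\ldots$. By rescaling them and applying Lemma \ref{lma:dense}, we find Lagrangians to which the theorems apply inside every Darboux ball, provided that $\omega(H_2(X))$ is discrete.
\item We prove nothing about embedded tori, or about Lagrangians that are not rational. Remark \ref{rmk:tori} shows where the argument stops for tori.
\end{enumerate}
\end{rmk}

Theorem \ref{thm:packing} also gives the order of growth of the packing number, and it has consequences for immersed Lagrangians and for the four-torus, where $b_2^+=3$.

\begin{cor}\label{cor:main}
\begin{enumerate}
\item Let $L\subset\R^4$ be a connected $\delta$-rational Lagrangian with $\chi(L)<0$. There is a constant $c>0$ such that, for all large $a$,
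$$c\,a^2\le P(L,B^4(a))<2a^2/\delta^2.$$
\item If such a Lagrangian projects injectively to $X=\R^4/\Lambda$ for a lattice $\Lambda$, then its image has packing number at most $4\Vol(X)/\delta^2$.
\item Let $X$ be a ball, or closed with $b_2^+(X)=1$. Let $K\subset X$ be the image of a Lagrangian immersion of a closed surface $F$, whose only singularities are $e$ transverse double points. If $K$ is connected and rational, and if $\chi(F)<2e$, then $P(K,X)$ is finite.
\end{enumerate}
In each case the statement about return times in Theorem \ref{thm:main} holds.
\end{cor}

\begin{proof}
(1): The upper bound is Theorem \ref{thm:packing} combined with Lemma \ref{lma:union}. For the lower bound, enclose $L$ in an open cube and take disjoint translates of this cube inside the ball. Since the ball is convex, each translate of $L$ is its image under a Hamiltonian isotopy supported in the ball.

(2): Suppose that there are $N$ disjoint Hamiltonian images. Hamiltonian diffeomorphisms of $X$ lift to symplectomorphisms of $\R^4$. The preimage of each of the $N$ images thus consists of the $\Lambda$-translates of a $\delta$-rational Lagrangian diffeomorphic to $L$, and all these translates are disjoint. As $a\to\infty$, the ball $B^4(a)$ contains $(1+o(1))N\Vol(B^4(a))/\Vol(X)$ of them. Apply Lemma \ref{lma:union} and Theorem \ref{thm:packing}, and let $a\to\infty$.

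(3): Let $K$ be $\delta$-rational, and let $\phi_1(K),\ldots,\phi_N(K)$ be disjoint. The images of a small neighbourhood of $K$ are then disjoint too. By Lemma \ref{lma:surgery} this neighbourhood contains a connected $\delta$-rational Lagrangian of Euler characteristic $\chi(F)-2e<0$. Lemma \ref{lma:union} and Theorem \ref{thm:packing} bound $N$ in terms of $X$ and $\delta$.

The last assertion is Lemma \ref{lma:return}.
\end{proof}

\subsection{The method and its origins}
In his classification of the Lagrangians near the Whitney immersion, G.~Dimitroglou Rizell \cite{DR} replaced the pseudoholomorphic lines of \cite{DGI} by constrained curves of higher degree, namely conics. To treat immersed spheres he stretched the neck around two disjoint Lagrangians at once. The shape of the broken curves was then determined from the index, the absence of contractible geodesics, and the symplectic action. Like him, we stretch the neck around disjoint Lagrangians at once, but we let both the degree and the number of Lagrangians grow.

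Two other ideas are borrowed. Forcing a curve to break into many pieces by a constraint near the Lagrangian, and then comparing areas, is due to K.~Cieliebak and K.~Mohnke \cite{CM2}; Hind and Kerman \cite{HK} applied such arguments to packings by tori. That curves of degree $d$ through $d(d+3)/2$ points detect volume is familiar from the theory of ECH capacities, most directly in the version of M.~Hutchings \cite{Hutchings}.

The new point is a count of the genus. Spheres of degree $d$ can be made to pass through only $3d-1$ points. This number is proportional to their area, and is too small for a packing bound. By allowing the full genus $(d-1)(d-2)/2$ we gain one point constraint for each handle. However, a constraint near a Lagrangian of negative Euler characteristic uses up at least \emph{two} handles, unless it disconnects the curve. The limit therefore has at least $d^2/2$ pieces outside of the Lagrangians. Each has area at least $\delta$, whereas the total area is linear in $d$.

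\section{Properties of rational Lagrangians}

We first check that rationality passes to the unions that we need.

\begin{lma}\label{lma:union}
\begin{enumerate}
\item A union of pairwise disjoint Hamiltonian images of a $\delta$-rational Lagrangian $L\subset X$ is $\delta$-rational.
\item A union of pairwise disjoint $\delta$-rational Lagrangians $L_1,\ldots,L_N\subset B^4(a)$ is $\delta$-rational, both in $B^4(a)$ and in $\CP^2(m\delta)\supset B^4(a)$ for any integer $m\ge a/\delta$.
\end{enumerate}
\end{lma}

\begin{proof}
(1): Take a two-chain with boundary $\sum_i\gamma_i$, where $\gamma_i$ is a cycle in $\phi_i(L)$. The chain swept out by $\gamma_i$ under a Hamiltonian isotopy from $\phi_i(L)$ to $L$ has zero area. Adding these chains gives a chain of the same area with boundary in $L$.

(2): Since the ball is contractible, $H_2(B^4(a),\bigcup_iL_i)=\bigoplus_iH_2(B^4(a),L_i)=\bigoplus_iH_1(L_i)$. By the exact sequence of the pair, these classes and the class of a line generate $H_2(\CP^2,\bigcup_iL_i)$.
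\end{proof}

\begin{lma}\label{lma:dense}
If $\omega(H_2(X))$ is discrete, then every Lagrangian $L\subset X$ has arbitrarily $C^\infty$-small Lagrangian perturbations that are rational.
\end{lma}

\begin{proof}
Rescale $\omega$ so that $[\omega]\in H^2(X;\R)$ is a rational class. Its lifts to $H^2(X,L;\R)$ form an affine subspace defined over $\mathbb{Q}$, whose direction is the image of $H^1(L;\R)$. Rational points are dense in this subspace. Replacing $L$ by the graph of a small closed one-form in a Weinstein neighbourhood changes the relative class of $\omega$, up to sign, by the image of the class of that form.
\end{proof}

Finally we resolve double points without changing the periods. This is the zero-area surgery that also appears in \cite{DR}, and the local model comes from \cite{EP}.

\begin{lma}\label{lma:surgery}
Let $K\subset X$ be the $\delta$-rational image of a Lagrangian immersion of a closed surface $F$, whose only singularities are $e$ transverse double points. Every neighbourhood of $K$ contains an embedded $\delta$-rational Lagrangian $L$ with $\chi(L)=\chi(F)-2e$. If $K$ is connected, then so is $L$.
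\end{lma}

\begin{proof}
Around each double point choose a small Darboux ball $O\subset\C^2$ in which
$$K\cap O=\{z_2=\pm\overline{z}_1\}\cap O=\{|z_1|=|z_2|,\ z_1z_2\in\R\}\cap O.$$
The map $\zeta=z_1z_2$ makes $\{|z_1|=|z_2|\ne0\}$ a circle bundle over $\C\setminus\{0\}$. On this hypersurface the primitive $\lambda=\frac12(|z_1|^2d\theta_1+|z_2|^2d\theta_2)$ of $\omega$ is the pull-back of $\eta=\frac12|\zeta|\,d\arg\zeta$. The preimage of an embedded curve $\gamma\subset\C\setminus\{0\}$ is therefore Lagrangian.

We choose $\gamma$ to agree with $\R$ outside of a very small disc, and to satisfy $\int_\gamma\eta=0$. To achieve this, first make a detour of size $\epsilon$ around the origin, which contributes $O(\epsilon)$ to the integral. Then replace a fixed segment of the positive real axis by a polar graph $\arg\zeta=f(|\zeta|)$ with $f$ of compact support. This contributes $-\frac12\int f$, which cancels the first contribution for a suitable small $f$.

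Let $L$ be obtained by replacing each $K\cap O$ with the cylinder over $\gamma$. The claims about the topology of $L$ are clear. The form $\lambda$ vanishes on $K\cap O$, and on the cylinder it has a primitive that vanishes at both ends. Hence any one-cycle in $L$ differs from a one-cycle in $K$ by cycles in the balls $O$ over which $\lambda$ integrates to zero. The latter bound chains of zero area, so $L$ is $\delta$-rational.
\end{proof}

\section{Pseudoholomorphic curves through many points}

In this section $X$ is closed with $b_2^+(X)=1$, so that $b_1(X)$ is even. For $B\in H_2(X)$ we write
\begin{equation}\label{eq:ng}
n(B)=\tfrac12\big(B\cdot B+c_1(B)-b_1(X)\big),\qquad g(B)=\tfrac12\big(B\cdot B-c_1(B)\big)+1.
\end{equation}
By the adjunction formula, $g(B)$ is the genus of a connected embedded pseudoholomorphic curve in the class $B$. A class is {\bf exceptional} if it contains an embedded symplectic sphere of self-intersection $-1$. The set of exceptional classes does not change under deformations of $\omega$; see \cite{McDuff}.

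\begin{thm}[\cite{Gromov,Taubes,McDuff,LL1,LL2}]\label{thm:curves}
Let $A\in H_2(X)$ satisfy $A\cdot A>0$, $\omega(A)>0$, and $A\cdot E\ge0$ for every exceptional class $E$. There is an integer $q_0\ge1$ with the following property. If $q\ge q_0$, then for a generic choice of a compatible almost complex structure $J$ and of $n(qA)$ points in $X$, there is a connected embedded $J$-holomorphic curve in the class $qA$ through these points. When $A$ is the class of a line in $\CP^2$, one can take $q_0=1$.
\end{thm}

The case of $\CP^2$ goes back to Gromov. For $b_1(X)=0$ see \cite[Lemma 2.2]{McDuff}, and for the general case see \cite[Sections 3 and 4]{LL2}. The wall-crossing formula shows that the Seiberg--Witten invariant of $qA$ is nonzero on a basis of $H_1(X)$ modulo torsion. By \cite{Taubes,LL1} this invariant counts embedded curves that meet $n(qA)$ points and $b_1(X)$ loops, and the hypotheses on $A$ make these curves connected. We have no use for the loops.

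The almost complex structures that we use later are not generic, so we record what remains true for them. By a {\bf closed $J$-curve} we mean a finite nonempty collection of nonconstant $J$-holomorphic maps from closed connected Riemann surfaces. Its genus, area and homology class are the sums of those of its members.

\begin{cor}\label{cor:curves}
Let $B=qA$ be as in Theorem \ref{thm:curves}. For every compatible $J$, and every set of at most $n(B)$ points, there is a closed $J$-curve in the class $B$, of genus at most $g(B)$, that passes through these points.
\end{cor}

\begin{proof}
Add points if necessary, approximate $J$ and the points by generic data, and apply Gromov compactness. The limit is a stable map of arithmetic genus $g(B)$ whose image contains the points. Take its nonconstant irreducible components.
\end{proof}

\section{Properties derived from broken curves of high genus}\label{sec:broken}

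In this section $X$ is closed, and $L=L_1\cup\ldots\cup L_N\subset X$ is a $\delta$-rational Lagrangian. Each component $L_i$ either has negative Euler characteristic or is a Klein bottle. We give $L_i$ a metric of constant negative curvature in the first case, and a flat metric in the second. The goal is Proposition \ref{prp:count}.

We write $|p|$ for the norm of a covector and $S^*L_i=\{|p|=1\}$. Periodic Reeb orbits in $S^*L_i$ correspond to oriented closed geodesics, none of which is contractible. In the negatively curved case all of these orbits are hyperbolic, and the geodesics have Morse index zero. In the flat case the Reeb flow is Morse--Bott.

A compatible almost complex structure on $T^*L_i$ is called {\bf admissible} if it is cylindrical on $\{|p|\ge1\}=[0,\infty)\times S^*L_i$. That is, on this subset it is invariant under fibrewise dilation, preserves the contact planes, and takes the Liouville vector field to the Reeb vector field. A {\bf punctured curve} is a nonconstant pseudoholomorphic map from a connected punctured Riemann surface which is asymptotic to a periodic Reeb orbit at each puncture.

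\subsection{Curves in the cotangent bundle of a hyperbolic surface}
The following index formula is well known; compare \cite[Section 1.7]{EGH} and \cite{CM2}. We include the argument since our main examples are non-orientable.

\begin{lma}\label{lma:index}
If $\chi(L_i)<0$, then a punctured curve $u\colon\dot S\to T^*L_i$ has Fredholm index $-\chi(\dot S)$.
\end{lma}

\begin{proof}
In dimension four the index is
\begin{equation}\label{eq:index}
\ind(u)=-\chi(\dot S)+2c_1^\Phi(u)+\sum_j\mu_{\operatorname{CZ}}^\Phi(\gamma_j),
\end{equation}
where the $\gamma_j$ are the asymptotic orbits and $\Phi$ is a trivialisation of the contact planes along them; see \cite{Wendl1}.

Suppose that $L_i$ is orientable, and let $\Phi$ be given by the tangent lines to the fibres of $S^*L_i$. Then $\mu_{\operatorname{CZ}}^\Phi(\gamma_j)$ is the Morse index of the geodesic \cite[Section 1.7]{EGH}, which is zero. The tangent bundle of $T^*L_i$ is the complexification of the oriented vertical bundle. Its determinant thus has a global trivialisation, which agrees with the one induced by $\Phi$ along the orbits. Hence $c_1^\Phi(u)=0$ and the formula follows.

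If $L_i$ is non-orientable, pull $u$ back to the cotangent bundle of the orientation cover. The new domain is an unbranched double cover of $\dot S$, possibly disconnected. The Conley--Zehnder index of a hyperbolic orbit doubles when the orbit is traversed twice, so all three terms in \eqref{eq:index} are doubled. The orientable case gives $2\ind(u)=-2\chi(\dot S)$.
\end{proof}

\begin{lma}\label{lma:point}
If $\chi(L_i)<0$, then there are an admissible $J_i$ and a point $x_i\in\{|p|<1\}\subset T^*L_i$ such that every punctured $J_i$-holomorphic curve $u\colon\dot S\to T^*L_i$ through $x_i$ satisfies $\chi(\dot S)\le-2$.
\end{lma}

\begin{proof}
Choose $J_i$ generically inside $\{|p|<1\}$. All somewhere injective punctured curves that meet this open set are then regular, and form countably many manifolds whose dimensions are given by the index; see \cite{Dragnev,Wendl2}. Those of index at most one, equipped with a marked point, form manifolds of dimension at most three. Their images under the evaluation map have measure zero, and we take $x_i$ outside of these images.

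A punctured curve $u$ through $x_i$ factors as $v\circ\varphi$, where $v\colon\dot S'\to T^*L_i$ is a somewhere injective punctured curve and $\varphi\colon\dot S\to\dot S'$ is a proper branched cover \cite{Wendl2}. By the choice of $x_i$ we have $\ind(v)\ge2$, so $\chi(\dot S')\le-2$ by Lemma \ref{lma:index}. The Riemann--Hurwitz formula gives $\chi(\dot S)\le\deg(\varphi)\chi(\dot S')\le-2$.
\end{proof}

\subsection{Stretching the neck around all components}
After rescaling the metrics, we can identify pairwise disjoint Weinstein neighbourhoods of the $L_i$ with $\{|p|\le2\}\subset T^*L_i$. When $\chi(L_i)<0$ we choose $J_i$ and $x_i$ as in Lemma \ref{lma:point}. For a Klein bottle we take any admissible $J_i$. Extend the $J_i$ from these neighbourhoods to a compatible almost complex structure $J^0$ on $X$.

For $\tau\ge0$ let $\rho_\tau$ be fibrewise multiplication by $e^{-\tau}$. Define $J^\tau$ to be $(\rho_\tau)_*J_i$ on the $i$th neighbourhood, and to be $J^0$ elsewhere. The two definitions agree on $\{1\le|p|\le2\}$, and $J^\tau$ is compatible with $\omega$ because $\rho_\tau$ is conformally symplectic. The subsets $\{e^{-\tau}\le|p|\le1\}$ are necks of length $\tau$. On $X\setminus L$ the $J^\tau$ converge to an almost complex structure $J^\infty$ with negative cylindrical ends.

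We need the following parts of the SFT compactness theorem.

\begin{thm}[\cite{BEHWZ,CM1}]\label{thm:sft}
Let $\Sigma$ be a closed connected surface, let $\tau_k\to\infty$, and let $u_k\colon(\Sigma,j_k)\to(X,J^{\tau_k})$ be pseudoholomorphic maps of a fixed area $a>0$. A subsequence converges to a building, which consists of a finite union $\Gamma\subset\Sigma$ of disjoint circles and a pseudoholomorphic map $u_S$ on each component $S$ of $\Sigma\setminus\Gamma$. Each $u_S$ takes values in the top level $X\setminus L$, in an intermediate level $\R\times S^*L$, or in the bottom level $T^*L$. Moreover:
\begin{enumerate}
\item Each circle of $\Gamma$ is either a node or a breaking circle. At a node the two adjacent maps lie in the same level, and they extend over the puncture with the same value. At a breaking circle they lie in consecutive levels, and are asymptotic to the same periodic Reeb orbit.
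\item If $u_S$ is constant, then $\chi(S)<0$.
\item The symplectic areas of the maps in the top level add up to $a$.
\item If $y_k\to y$ in $T^*L$ and $\rho_{\tau_k}(y_k)\in u_k(\Sigma)$, then $y$ lies on a nonconstant map in the bottom level, extended over its nodes.
\end{enumerate}
\end{thm}

We call the components $S$ the {\bf pieces} of the building.

\begin{lma}\label{lma:lower}
Every piece $S$ below the top level satisfies $\chi(S)\le0$.
\end{lma}

\begin{proof}
Otherwise $S$ is a sphere or a disc, and $u_S$ is nonconstant by Part (2) of Theorem \ref{thm:sft}. After filling in a possible node, $u_S$ is a closed sphere or a plane in $T^*L$ or in $\R\times S^*L$. A closed sphere is excluded by exactness. A plane would project to a null-homotopy of a closed geodesic in $L$.
\end{proof}

\subsection{Counting the components in the top level}
To each component $L_i$ we assign a constraint $Y_i^\tau\subset X$ and a weight $w_i$ by
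$$(Y_i^\tau,w_i)=\begin{cases}(\{\rho_\tau(x_i)\},\,2),&\text{if }\chi(L_i)<0,\\ (L_i,\,1),&\text{if $L_i$ is a Klein bottle.}\end{cases}$$

\begin{prp}\label{prp:count}
Assume that for every $\tau\ge0$ there is a closed $J^\tau$-curve of area $a$ and of genus at most $g$ which meets all of $Y_1^\tau,\ldots,Y_N^\tau$. Then
$$\frac a\delta\ \ge\ \sum_{i=1}^Nw_i-g+1.$$
\end{prp}

\begin{proof}
{\em Step I: Reducing to a connected domain.}
Each member of a closed curve has area in $\delta\Z_{>0}$, so there are at most $a/\delta$ members. Assign each index $i$ to one member that meets $Y_i^\tau$. There are finitely many possibilities for the number of members, their areas, their genera, and this assignment. These data are therefore constant along some sequence $\tau_k\to\infty$.

It is enough to prove the following. If $u_k\colon\Sigma\to X$ is a sequence as in Theorem \ref{thm:sft}, of area $a'$ and genus $g'$, and if $u_k$ meets $Y_i^{\tau_k}$ for all $i$ in a subset $I\subset\{1,\ldots,N\}$, then
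\begin{equation}\label{eq:connected}
\frac{a'}\delta\ \ge\ \sum_{i\in I}w_i-g'+1.
\end{equation}
Indeed, the proposition follows by summing \eqref{eq:connected} over the members.

Pass to a limit building. Let $\Sigma^+\subset\Sigma$ be the closure of the union of the pieces in the top level, and let $\Sigma^-$ be the closure of the union of the other pieces. These are compact subsurfaces whose common boundary consists of breaking circles. Since $a'>0$, the surface $\Sigma^+$ is nonempty. Let $T$ be the number of its components.

{\em Step II: An upper bound for $T$.}
Let $W$ be a component of $\Sigma^+$. All circles of $\Gamma$ in its interior are nodes. At each boundary circle, the adjacent map in the top level converges inside $X$ to a closed geodesic on $L$. The maps on the pieces of $W$ thus combine to a continuous map $(W,\partial W)\to(X,L)$. The sum of their areas is the value of $\omega$ on the resulting class in $H_2(X,L)$, and so it lies in $\delta\Z$.

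This sum is positive. If $W$ has boundary, then a piece adjacent to the boundary is nonconstant. If not, then $W=\Sigma$ and the sum is $a'$. Part (3) of Theorem \ref{thm:sft} now gives
\begin{equation}\label{eq:upper}
T\le a'/\delta.
\end{equation}

{\em Step III: The components below the top level.}
Let $Z$ be a component of $\Sigma^-$, of genus $h(Z)$ and with $s(Z)$ boundary circles. Consider the integer
$$w(Z)=h(Z)+s(Z)-1=\tfrac12\big(s(Z)-\chi(Z)\big).$$
We have $s(Z)\ge1$, because $\Sigma$ is connected and $\Sigma^+\neq\emptyset$. The Euler characteristic of $Z$ is the sum of those of its pieces, and all terms in this sum are nonpositive by Lemma \ref{lma:lower}. Hence $w(Z)\ge1$. If one of the pieces has Euler characteristic at most $-2$, then $w(Z)\ge3/2$, and hence $w(Z)\ge2$.

Take $i\in I$. By Part (4) of Theorem \ref{thm:sft} there is a nonconstant piece $S_i$ in $T^*L_i$. When $L_i$ is a Klein bottle, we apply Part (4) to a convergent subsequence of intersection points with $L_i$. When $\chi(L_i)<0$, we apply it with $y_k=x_i$. In that case $S_i$ is the domain of a punctured curve through $x_i$ with finitely many points removed, so $\chi(S_i)\le-2$ by Lemma \ref{lma:point}.

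In both cases the component $Z_i\supset S_i$ of $\Sigma^-$ satisfies $w(Z_i)\ge w_i$. By Part (1) of Theorem \ref{thm:sft}, all pieces of $Z_i$ lie over the same component $L_i$ of $L$. The $Z_i$ are thus distinct, and
\begin{equation}\label{eq:weights}
\sum_Zw(Z)\ \ge\ \sum_{i\in I}w_i.
\end{equation}

{\em Step IV: A lower bound for $T$.}
The surface $\Sigma^+$ has $T$ components and $\sum_Zs(Z)$ boundary circles, so $\chi(\Sigma^+)\le2T-\sum_Zs(Z)$. Therefore
$$2-2g'=\chi(\Sigma^+)+\sum_Z\chi(Z)\ \le\ 2T-2\sum_Zw(Z),$$
that is, $T\ge\sum_Zw(Z)-g'+1$. Together with \eqref{eq:upper} and \eqref{eq:weights} this proves \eqref{eq:connected}.
\end{proof}

\section{The proof of Theorem \ref{thm:packing}}

Suppose first that $X$ is closed, and let $B=qA$ be a class as in Theorem \ref{thm:curves}. Take an integer $n$ with $1\le n\le\min(N,n(B))$. The Lagrangian $L_1\cup\ldots\cup L_n$ is $\delta$-rational, and we stretch the neck around it as in Section \ref{sec:broken}. For each $\tau$, Corollary \ref{cor:curves} gives a closed $J^\tau$-curve in the class $B$ through the $n$ points $\rho_\tau(x_i)$. Proposition \ref{prp:count} then shows that
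\begin{equation}\label{eq:key}
\frac{\omega(B)}\delta\ \ge\ 2n-g(B)+1.
\end{equation}
In particular, by \eqref{eq:ng},
\begin{equation}\label{eq:full}
N\ge n(B)\ge 1\quad\Longrightarrow\quad\frac{\omega(B)}\delta\ \ge\ \frac{B\cdot B+3c_1(B)}2-b_1(X).
\end{equation}

\begin{proof}[Proof of Part (1)]
We may assume that $N\ge1$. Let $X=\CP^2(a)$. Rationality implies that $a=m\delta$ for an integer $m$. Inequality \eqref{eq:key}, for the class of a line and $n=1$, gives $m\ge3$.

For the class $B$ of degree $d\ge1$ we have $n(B)=d(d+3)/2$. The inequality in \eqref{eq:full} reads $dm\ge(d^2+9d)/2$, or equivalently $d\le2m-9$. It fails for $d=2m-4\ge2$, and consequently
$$N<\frac{(2m-4)(2m-1)}2=2m^2-5m+2<2(m-1)^2.$$
This is less than $2m^2=4\Vol(X)/\delta^2$.

Now let $X=B^4(a)$ and $m=\lceil a/\delta\rceil$. By Lemma \ref{lma:union} the union of the $L_i$ is $\delta$-rational in $\CP^2(m\delta)$. The bound just proved gives
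$$N<2(m-1)^2<2a^2/\delta^2=4\Vol(X)/\delta^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Part (2)]
Write $\omega(H_2(X))=\delta_0\Z$ with $\delta_0>0$. Then $m=\delta_0/\delta$ is a positive integer. Choose $A\in H_2(X)$ whose image in real homology is Poincar\'e dual to $[\omega]/\delta_0$. This class depends only on $(X,\omega)$ and satisfies the hypotheses of Theorem \ref{thm:curves}. Moreover,
$$A\cdot A=2\Vol(X)/\delta_0^2\ge1\qquad\text{and}\qquad\omega(A)=\delta_0\,A\cdot A.$$
Increase $q_0$ so that $n(qA)\ge1$ for all $q\ge q_0$. If $q\ge q_0$ and $N\ge n(qA)$, then \eqref{eq:full} gives
$$qm\,A\cdot A\ \ge\ \tfrac12\big(q^2A\cdot A+3q\,c_1(A)\big)-b_1(X),$$
and hence $q\le2m+3|c_1(A)|+2b_1(X)$.

Fix an integer $C_1\ge q_0$ that is larger than $3|c_1(A)|+2b_1(X)$, and take $q=2m+C_1$. We conclude that
$$N<n(qA)\le2m^2A\cdot A+C_2m=\frac{4\Vol(X)}{\delta^2}+\frac{C_2\delta_0}{\delta},$$
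where $C_2$ depends only on $(X,\omega)$.
\end{proof}

\begin{rmk}\label{rmk:tori}
The cotangent bundle of a flat torus is foliated by holomorphic cylinders, so Lemma \ref{lma:point} fails for it. A point constraint near a torus only has weight one. In $\CP^2(m\delta)$ the count then gives
$$dm\ \ge\ \frac{d(d+3)}2-\frac{(d-1)(d-2)}2+1=3d.$$
This is the inequality $m\ge3$ of Cieliebak and Mohnke \cite{CM2}, and it places no restriction on the number of tori.
\end{rmk}

\section{The proof of Theorem \ref{thm:main}}

\subsection{Finiteness of the packing number}
Let $L$ be $\delta$-rational. If $X$ is a ball, we embed it in $\CP^2(m\delta)$ as in Lemma \ref{lma:union}. Compactly supported Hamiltonian isotopies extend by the identity, so it suffices to treat closed $X$.

If $c_1(X)\cdot[\omega]>0$, then $X$ is $\CP^2$ or a possibly trivial blow-up of a ruled surface, by A.-K.~Liu \cite{Liu} and H.~Ohta and K.~Ono \cite{OO}. In particular $b_2^+(X)=1$ and $H_1(X)$ is torsion-free. Thus $b_2^+(X)=1$ under either hypothesis of the theorem.

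Let $L_1,\ldots,L_N$ be pairwise disjoint Hamiltonian images of $L$. Their union is $\delta$-rational by Lemma \ref{lma:union}. There are three cases.

{\em Case I: $\chi(L)<0$.} Theorem \ref{thm:packing} bounds $N$.

{\em Case II: $\chi(L)>0$.} A Lagrangian sphere has self-intersection number $-2$, and a Lagrangian $\RP^2$ has nonzero self-intersection number modulo two. Hence $N=1$.

{\em Case III: $L$ is a Klein bottle and $c_1(X)\cdot[\omega]>0$.} Under these assumptions $[L]\ne0$ in $H_2(X;\Z/2)$. This is a theorem of S.~Nemirovski \cite{Nemirovski}, following work of V.~Shevchishin \cite{Shevchishin}. Since $H_1(X)$ is torsion-free, every class in $H_2(X;\Z/2)$ has an integral lift. There is thus a class $B_0\in H_2(X)$ with $B_0\cdot[L]=1$ modulo two.

Let $A$ be the class from the proof of Part (2) of Theorem \ref{thm:packing}, and set $A'=2rA+B_0$ for a large integer $r$. Then $A'\cdot A'>0$ and $\omega(A')>0$. Furthermore, $A'$ is Poincar\'e dual to a positive multiple of $\omega+\frac{\delta_0}{2r}\beta$, where $\beta$ is a fixed closed form dual to $B_0$. For large $r$ this is a symplectic deformation of $\omega$, so $A'\cdot E>0$ for all exceptional classes $E$.

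Apply Theorem \ref{thm:curves} to $A'$, and take $B=qA'$ with $q\ge q_0$ odd. This class does not depend on $N$ or on the $L_i$. We have $B\cdot[L_i]=1$ modulo two, so every closed curve in the class $B$ meets every $L_i$. Corollary \ref{cor:curves} and Proposition \ref{prp:count} give
$$N\le\omega(B)/\delta+g(B)-1.$$

In all three cases $P(L,X)$ is finite.

\subsection{From packings to return times}
The remaining step is a standard pigeonhole argument; the passage from packing bounds to recurrence is also made in \cite{PS}.

\begin{lma}\label{lma:return}
Let $K\subset X$ be a nonempty compact subset with $P=P(K,X)<\infty$, and let $\phi$ be a Hamiltonian diffeomorphism. The first return time of $K$ is at most $P$, and the set of return times has bounded gaps and lower density at least $1/P$.
\end{lma}

\begin{proof}
Let $R=\{k\in\Z;\ \phi^k(K)\cap K\neq\emptyset\}$. Then $0\in R=-R$, and $\phi^k(K)$ meets $\phi^l(K)$ if and only if $k-l\in R$. Two of the sets $K,\phi(K),\ldots,\phi^P(K)$ intersect, which proves the first claim.

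A set of integers in which no two distinct elements differ by an element of $R$ has at most $P$ elements. Let $D$ be a maximal set of this kind. By maximality,
$$\Z=\bigcup_{s\in D}(R+s).$$
Since $D$ is finite, $R$ has bounded gaps. Counting the integers in $[1,\ell]$ gives
$$\ell\ \le\ P\,\big|R\cap[1,\ell]\big|+\sum_{s\in D}|s|,$$
and the bound on the density follows by letting $\ell\to\infty$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{BEHWZ} F.~Bourgeois, Y.~Eliashberg, H.~Hofer, K.~Wysocki, E.~Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003) 799--888.

\bibitem{BS} F.~Bro\'ci\'c, E.~Shelukhin, \emph{A counterexample to Lagrangian Poincar\'e recurrence}, preprint (2024).

\bibitem{CM1} K.~Cieliebak, K.~Mohnke, \emph{Compactness for punctured holomorphic curves}, J. Symplectic Geom. 3 (2005) 589--654.

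\bibitem{CM2} K.~Cieliebak, K.~Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. 212 (2018) 213--295.

\bibitem{DR} G.~Dimitroglou Rizell, \emph{The classification of Lagrangians nearby the Whitney immersion}, Geom. Topol. 23 (2019) 3367--3458; arXiv:1712.01182.

\bibitem{DGI} G.~Dimitroglou Rizell, E.~Goodman, A.~Ivrii, \emph{Lagrangian isotopy of tori in $S^2\times S^2$ and $\CP^2$}, Geom. Funct. Anal. 26 (2016) 1297--1358.

\bibitem{Dragnev} D.~Dragnev, \emph{Fredholm theory and transversality for noncompact pseudoholomorphic maps in symplectizations}, Comm. Pure Appl. Math. 57 (2004) 726--763.

\bibitem{EGH} Y.~Eliashberg, A.~Givental, H.~Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume, Part II (2000) 560--673.

\bibitem{EP} Y.~Eliashberg, L.~Polterovich, \emph{The problem of Lagrangian knots in four-manifolds}, in ``Geometric topology (Athens, GA, 1993)'', Amer. Math. Soc. (1997) 313--327.

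\bibitem{Faisal} S.~Faisal, \emph{Packing integral Lagrangian tori}, arXiv:2612.00357.

\bibitem{GG1} V.~Ginzburg, B.~G\"urel, \emph{Hamiltonian pseudo-rotations of projective spaces}, Invent. Math. 214 (2018) 1081--1130.

\bibitem{GG2} V.~Ginzburg, B.~G\"urel, \emph{Approximate identities and Lagrangian Poincar\'e recurrence}, Arnold Math. J. 5 (2019) 5--14.

\bibitem{Givental} A.~Givental, \emph{Lagrangian imbeddings of surfaces and unfolded Whitney umbrella}, Funct. Anal. Appl. 20 (1986) 197--203.

\bibitem{Gromov} M.~Gromov, \emph{Pseudoholomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985) 307--347.

\bibitem{HK} R.~Hind, E.~Kerman, \emph{Packing Lagrangian tori}, Geom. Topol. 28 (2024); arXiv:2109.01772.

\bibitem{Hutchings} M.~Hutchings, \emph{An elementary alternative to ECH capacities}, Proc. Natl. Acad. Sci. USA 119 (2022).

\bibitem{JS} D.~Joksimovi\'c, S.~Seyfaddini, \emph{A H\"older-type inequality for the $C^0$ distance and Anosov--Katok pseudo-rotations}, Int. Math. Res. Not. (2024).

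\bibitem{LL1} T.-J.~Li, A.-K.~Liu, \emph{The equivalence between SW and Gr in the case where $b^+=1$}, Int. Math. Res. Not. (2001) 335--345.

\bibitem{LL2} T.-J.~Li, A.-K.~Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001) 331--370.

\bibitem{Liu} A.-K.~Liu, \emph{Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996) 569--585.

\bibitem{MS} C.~Y.~Mak, I.~Smith, \emph{Non-displaceable Lagrangian links in four-manifolds}, Geom. Funct. Anal. 31 (2021) 438--481.

\bibitem{McDuff} D.~McDuff, \emph{From symplectic deformation to isotopy}, in ``Topics in symplectic 4-manifolds (Irvine, CA, 1996)'', Int. Press (1998) 85--99.

\bibitem{Nemirovski} S.~Nemirovski, \emph{Homology class of a Lagrangian Klein bottle}, Izv. Math. 73 (2009) 689--698.

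\bibitem{OO} H.~Ohta, K.~Ono, \emph{Notes on symplectic 4-manifolds with $b_2^+=1$, II}, Internat. J. Math. 7 (1996) 755--770.

\bibitem{PS} L.~Polterovich, E.~Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. 159 (2023) 2483--2520.

\bibitem{Schmitz} J.~Schmitz, \emph{A counterexample to Lagrangian Poincar\'e recurrence in dimension four}, preprint (2024).

\bibitem{Shevchishin} V.~Shevchishin, \emph{Lagrangian embeddings of the Klein bottle and combinatorial properties of mapping class groups}, Izv. Math. 73 (2009) 797--859.

\bibitem{Taubes} C.~H.~Taubes, \emph{Seiberg--Witten and Gromov invariants for symplectic 4-manifolds}, Int. Press (2000).

\bibitem{Wendl1} C.~Wendl, \emph{Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. 85 (2010) 347--407.

\bibitem{Wendl2} C.~Wendl, \emph{Lectures on symplectic field theory}, arXiv:1612.01009.

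\end{thebibliography}

\end{document}
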